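\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{dfn}{Definition}[section]
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{cor}[dfn]{Corollary}
\newtheorem{ques}[dfn]{Question}

\newcommand{\Hy}{\mathbb H}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\Gamma}
\newcommand{\ve}{\varepsilon}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\FP}{\mathrm{FP}}

\begin{document}

\title{On the Volume of Hyperbolic Manifolds and their Complexity
in the Middle Dimension.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent For $n\ge4$, the volume of a hyperbolic $n$-manifold is determined,
up to a factor depending on $n$, by the least number of simplices of dimension
$\lceil n/2\rceil$ in a classifying space of its fundamental group. We deduce
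this from a Cooper inequality for polyhedra carrying the twisted homology of
degree $k$, and prove that this inequality holds exactly when $k\ge n/2$.
\end{abstract}

\section{Introduction.}

\noindent{\bf Complexity of groups and hyperbolic volume.}
Let $M=\Hy^n/\G$ be a hyperbolic manifold of finite volume, $n\ge3$. (All our
hyperbolic manifolds are complete and orientable.) By Mostow--Prasad rigidity
$\Vol(M)$ is an invariant of $\G$, and one would like to estimate it from a
combinatorial description of this group. By the work of Gromov and Thurston
\cite{Th}, the number of simplices in a triangulation of $M$ bounds the volume.
In dimension 3 a presentation of $\G$ is already enough. Let $T(\G)$ be the
least number of triangles in a presentation complex of $\G$, an invariant due
to Delzant \cite{De}. Cooper \cite{C} proved for closed 3-manifolds that
$$\Vol(M)\le\pi\, T(\G).$$
Delzant and Potyagailo \cite{DP} extended this inequality to complexes on which
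$\G$ acts with elementary stabilizers, and showed that the resulting relative
invariant is comparable to the volume. They asked whether $T(\G)$ bounds the
volume linearly in higher dimensions \cite[Question 5.1]{DP}, and recorded
Gromov's observation that it does for closed 4-manifolds.

We study the problem behind this question: how much of a classifying space of
$\G$ is needed in order to see the volume?

\begin{dfn}
Let $\mathcal E$ be a family of subgroups of $\G$. Consider the
$(k-1)$-connected complexes $P$ of dimension at most $k$ on which $\G$ acts
simplicially, with finitely many orbits of simplices and with vertex
stabilizers in $\mathcal E$. We denote by $T_k(\G,\mathcal E)$ the least number
of orbits of $k$-simplices of such a complex. If $\mathcal E$ consists of the
trivial group we write $T_k(\G)$.
\end{dfn}

Simplices need not be determined by their vertices, so $T_1$ is the rank and
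$T_2=T$. We write $E$ for the family of all elementary subgroups of $\G$,
including the trivial one.

Upper bounds for complexity in terms of volume are well understood
\cite{Ge,BGS}. Lower bounds are scarcer. Cooper's argument applies the
isoperimetric inequality to the complement of a complex, and so it is confined
to codimension one. Lazarovich \cite{La} obtained linear lower bounds for all
one-ended hyperbolic groups acting freely and cocompactly on a given graph. He
counts only cells of dimension at most 2, but for a cocompact lattice $\G$ his
complexes are $n$-dimensional with $(n-1)$-connected universal cover. Finally,
if $n$ is even then $T_{n/2}(\G)$ is at least the middle $\ell^2$-Betti number,
which is proportional to the volume. If $n$ is odd, all $\ell^2$-Betti numbers
vanish.

\bigskip

\noindent{\bf Main Results.}
Our first theorem says that, whatever the parity of $n$, half of the
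classifying space suffices.

\bigskip

\noindent{\bf Theorem A.} {\it Let $n\ge3$ and $n/2\le k\le n-1$. There is a
constant $C=C(n)$ such that every hyperbolic $n$-manifold $M=\Hy^n/\G$ of
finite volume satisfies
$$C^{-1}\,T_k(\G,E)\le\Vol(M)\le C\,T_k(\G,E).$$
If moreover $k\le n-2$, then
$$C^{-1}\,T_k(\G)\le\Vol(M)\le C\,T_k(\G).$$}

\medskip

The case $n=3$, $k=2$ is the comparison of Delzant and Potyagailo. The
inequalities on the left follow quickly from \cite{BGS}. Those on the right
come from a geometric statement, for which we need one more definition.

\begin{dfn}
A subset $Z\subset M$ is a {\bf $k$-carrier} if the map
$H_k(Z;V)\to H_k(M;V)$ is onto for every $\Q\G$-module $V$. A
{\bf $k$-polyhedron} in $M$ is a finite union $Z$ of smooth singular simplices
of dimension at most $k$, and $\vol_k(Z)$ is the sum of their $k$-volumes.
\end{dfn}

For instance the $k$-skeleton of any cell decomposition of $M$ is a
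$k$-carrier, as is the image of any $k$-connected map to $M$.

\bigskip

\noindent{\bf Theorem B.} {\it (Cooper inequality from the middle dimension on.)
Let $n\ge3$ and $n/2\le k\le n-1$. There is a constant $C=C(n)$ with the
following property. Let $M$ be a hyperbolic $n$-manifold of finite volume, let
$A$ be a union of disjoint closed horoball neighborhoods of all its cusps, and
let $Z$ be a $k$-polyhedron. If $Z\cup A$ is a $k$-carrier, then
$$\Vol(M)\le C\,\bigl(\vol_k(Z)+\Vol(A)\bigr).$$
In particular $\Vol(M)\le C\vol_k(Z)$ if $Z$ itself is a $k$-carrier.}

\bigskip

Below the middle dimension this inequality is false.

\bigskip

\noindent{\bf Theorem C.} {\it Let $M$ be a closed arithmetic hyperbolic
$n$-manifold of simplest type with a fixed smooth triangulation, and let
$1\le k<n/2$. For every $\ve>0$ there is a cover $M'\to M$ of some finite degree
$d$ with a $k$-carrier which is the union of at most $\ve d$ simplices of
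dimension $k$ of the lifted triangulation.}

\bigskip

\begin{cor}
For $n\ge4$ the ratio $\Vol(M)/T_{\lceil n/2\rceil}(\G)$ lies between two
positive constants depending only on $n$. Thus in dimensions 5 and 6 the volume
is comparable to the least number of orbits of tetrahedra in a 2-connected
complex with a free cocompact action of $\G$.
\end{cor}

\begin{proof}
We have $\lceil n/2\rceil\le n-2$, so the second part of Theorem A applies.
\end{proof}

\begin{cor}
Let $n\ge3$ and $1\le k\le n-1$. The infimum of $\vol_k(Z)/\Vol(M)$, over all
closed hyperbolic $n$-manifolds $M$ and all $k$-polyhedra $Z\subset M$ which are
$k$-carriers, is positive if and only if $k\ge n/2$.
\end{cor}

\begin{proof}
Closed arithmetic manifolds of simplest type exist in every dimension, so this
follows from Theorems B and C.
\end{proof}

Theorem C concerns carriers. It does not decide whether the homotopical
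invariant $T_k$ bounds the volume for $2\le k<n/2$. In particular, for $n\ge5$
it refutes only a homological version of \cite[Question 5.1]{DP}.

The idea of Theorem B is to use the $\ell^2$-homology of a different group. Put
$q=n-k$. Since $2q\le n$, we can place a triangulated copy of $\Hy^{2q}$ at
random in $\Hy^n$. If $Z$ is small, its preimage meets only a small proportion
of the $q$-simplices, so some nontrivial $\ell^2$-homology class of $\Hy^{2q}$
avoids it. Poincar\'e duality in $M$ shows that this cannot happen for a
carrier. The dimension count for random subcomplexes is in the spirit of
\cite{Ga}. The use of middle $\ell^2$-homology for isoperimetric questions in
even dimensions appears in \cite{Bo}.

Section 2 contains three elementary lemmas. Theorem B is proved in Section 3 and
Theorem A in Section 4. Section 5, which is independent of these, proves
Theorem C by fibering $\G$ algebraically $k$ times in succession. Section 6
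lists some questions.

\section{Preliminary results.}

In Sections 2 and 3 we put $q=n-k$, so that $1\le q\le n/2$, and
$G={\rm Isom}^+(\Hy^n)$. We write $N_r(X)$ for the closed $r$-neighborhood of
$X$. Fix once and for all a totally geodesic subspace
$S\cong\Hy^{2q}$ of $\Hy^n$, a subgroup $\Lambda<G$ acting on $S$ as the
fundamental group of a closed hyperbolic $2q$-manifold, and a smooth
$\Lambda$-invariant triangulation $Y$ of $S$. These data do not depend on $M$.
By Dodziuk's theorem \cite{Do} (see also \cite{Lu}), the $\ell^2$-Betti numbers
of a closed hyperbolic manifold vanish outside the middle dimension, and
$$\beta:=b_q^{(2)}(\Lambda)=|\chi(S/\Lambda)|>0.$$

Let $K$ be a simplicial complex of dimension at most $n$ and $p:K^{(0)}\to S$ a
map. We call a linear map $C_*(K)\to C_*(Y)$ {\it $c$-controlled} over $p$ if it
takes each simplex $\sigma$ to a chain of $\ell^1$-norm at most $c$ supported in
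$N_c(p(\sigma^{(0)}))$. Our chain maps preserve augmentations.

\begin{lem}\label{chain}
For every $r$ there is $c(r)$ with the following property. If $p$ takes adjacent
vertices to points at distance at most $r$, then there is a $c(r)$-controlled
chain map $p_\#$ over $p$ which vanishes on every simplex of positive dimension
on whose vertices $p$ is constant. Any two controlled chain maps over $p$ are
connected by a controlled chain homotopy.
\end{lem}

\begin{proof}
The complex $Y$ is contractible and cocompact. Hence a reduced cycle of bounded
norm and bounded diameter bounds a chain of bounded norm within bounded distance
of it. Construct the map and the homotopy by induction on dimension, using such
fillings and always filling the zero cycle by zero. On vertices, let $p_\#(v)$
be a vertex nearest to $p(v)$, chosen as a function of the point $p(v)$.
\end{proof}

Let $\Pi:\Hy^n\to S$ be the nearest point projection. It is 1-Lipschitz.

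\begin{lem}\label{horo}
Let $B$ be a closed horoball. If $B$ meets $S$, then $\Pi(B)\subset N_1(B)$.
Otherwise $\Pi(B)\subset N_1(o_B)$, where $o_B$ is the point of $S$ closest to
$B$.
\end{lem}

\begin{proof}
Let $b\in B$ and $y=\Pi(b)$. If $s\in B\cap S$, the triangle $b,y,s$ has a right
angle at $y$. So $y$ is within $\log(1+\sqrt2)<1$ of the side $[b,s]\subset B$.

If $B\cap S=\emptyset$, use the upper half-space model in which $B$ is centered
at $\infty$ and $o_B$ has height 1. Then $b$ has height greater than 1. Suppose
$y\ne o_B$. The hyperplane through $y$ orthogonal to $[o_B,y]$ contains $b$, and
it is a hemisphere of radius $1/\sinh d(o_B,y)$. Hence $\sinh d(o_B,y)<1$.
\end{proof}

Let $\mathbb P$ be the $G$-invariant probability measure on $\G\backslash G$.

\begin{lem}\label{kin}
There is $\kappa=\kappa(n)$ such that, for every $q$-simplex $\tau$ of $Y$ and
every $k$-polyhedron $Z\subset M$,
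$$\mathbb P\{\G g:\text{ the image of $g\tau$ in $M$ meets }Z\}
\le\kappa\,\frac{\vol_q(\tau)\vol_k(Z)}{\Vol(M)}.$$
\end{lem}

\begin{proof}
Normalize the Haar measure of $G$ so that it projects to the volume of $\Hy^n$.
Then $\G\backslash G$ has mass $\Vol(M)$. Choose one lift $\sigma$ of each
simplex of $Z$. The event in question is covered by the images of the sets
$\{g\in G:g\tau\cap\sigma\ne\emptyset\}$. Since $q+k=n$, Poincar\'e's formula of
integral geometry \cite{Sa} bounds the measure of such a set by
$\kappa\vol_q(\tau)\vol_k(\sigma)$. In particular the measure is zero when
$\dim\sigma<k$.
\end{proof}

\section{Proof of the higher Cooper inequality.}

In this section we prove Theorem B. Its last assertion follows from the first by
shrinking $A$. So assume that $Z\cup A$ is a $k$-carrier. Put $R=c(3)+1$, fix
$0<\eta<1$, and let
$$Z_\eta=N_\eta(Z)\cup N_R(A)\subset M.$$
Given $g\in G$, we call a $q$-simplex $\tau$ of $Y$ {\it bad} if the image of
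$g\tau$ in $M$ meets $Z_\eta$. This depends only on $\G g$.

\begin{prop}\label{orth}
Fix $g\in G$. Let $z$ be a square summable real $q$-cycle of $Y$ and $\alpha$ a
square summable real $q$-cocycle of $Y$. If both vanish on all bad simplices,
then $\langle\alpha,z\rangle=0$.
\end{prop}

\begin{proof}
After conjugating $\G$ we may assume $g=1$. Let $M_0$ be the complement of the
interior of $A$. Triangulate this compact manifold so that the simplices of its
preimage $\widetilde M_0\subset\Hy^n$ have diameter less than $\eta$. Let $U$ be
the union of the closed simplices which meet $M\setminus Z_\eta$. It is a finite
subcomplex disjoint from $Z\cup A$. Denote its preimage by $\widetilde U$.

We shall use repeatedly that, for complexes in $\Hy^n$ with boundedly many
simplices meeting each unit ball, a linear map taking each simplex to a chain of
bounded norm at bounded distance is $\ell^2$-bounded.

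\medskip

\noindent{\bf Step 1.} {\it Extension of $\alpha$.}
Define $p$ on the vertices of $\widetilde M_0$ as follows. If $v$ lies on the
boundary of a horoball $B$ over $A$ which misses $S$, put $p(v)=o_B$. Otherwise
put $p(v)=\Pi(v)$. By Lemma \ref{horo} we have $d(p(v),\Pi(v))\le1$, so Lemma
\ref{chain} applies with $r=3$. Put $\hat\alpha=\alpha\circ p_\#$.

This cocycle vanishes on $\partial\widetilde M_0$. Indeed, let $\sigma$ be a
$q$-simplex in the boundary of a horoball $B$. If $B$ misses $S$ then
$p_\#\sigma=0$, since $q\ge1$. If $B$ meets $S$ then $p_\#\sigma$ is supported in
$N_R(B)$ by Lemma \ref{horo}, hence on bad simplices.

Call a cochain on $\widetilde M_0$, or on $\widetilde U$, {\it admissible} if it
is square summable on $N_\rho(S)$ for every $\rho$. On each such neighborhood
$p$ moves points a bounded distance, so $\hat\alpha$ is admissible. Fix
$o\in\Hy^n$ and put
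$$V=\Bigl\{u:\G\to\R\ \Bigm|\ \sum_{\gamma o\in N_\rho(S)}u(\gamma)^2<\infty
\text{ for every }\rho\Bigr\}.$$
This space is invariant under right translations, so it is a $\Q\G$-module.
Sending a cochain $a$ to the map $\sigma\mapsto(\gamma\mapsto a(\gamma\sigma))$
identifies admissible cochains with cochains on $M_0$, or on $U$, with
coefficients in $V$. Thus $\hat\alpha$ defines a class in
$H^q(M_0,\partial M_0;V)$.

\medskip

\noindent{\bf Step 2.} {\it On $\widetilde U$ we have $\hat\alpha=\delta b$ with
$b$ admissible.}
Poincar\'e--Lefschetz duality identifies the restriction map
$H^q(M_0,\partial M_0;V)\to H^q(U;V)$ with the natural map
$$H_k(M;V)\longrightarrow H_k(M,M\setminus U;V).$$
The latter is zero, because $M\setminus U$ contains the $k$-carrier $Z\cup A$.

\medskip

\noindent{\bf Step 3.} {\it Evaluation on $z$.}
Let $K\subset Y$ be the union of the $q$-simplices which are not bad. Then
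$K\subset\widetilde U$ as sets. Both triangulations are cocompact, so after
finitely many barycentric subdivisions of $K$ this inclusion has a simplicial
approximation. Let $s:C_*(K)\to C_*(\widetilde U)$ be the resulting chain map.
It is $\ell^2$-bounded, so $\hat z=s(z)$ is a square summable cycle supported in
$N_1(S)$. Since $b$ is square summable there,
$$\langle\hat\alpha,\hat z\rangle=\langle b,\partial\hat z\rangle=0.$$
On the other hand, $p_\#\circ s$ and the inclusion $C_*(K)\to C_*(Y)$ are both
controlled over the inclusion $K^{(0)}\to S$. By Lemma \ref{chain} they are
connected by an $\ell^2$-bounded homotopy $h$. So $p_\#\hat z-z=\partial(hz)$, and
$\langle\alpha,z\rangle=\langle\alpha,p_\#\hat z\rangle
=\langle\hat\alpha,\hat z\rangle=0$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $\tau_1,\dots,\tau_\nu$ represent the $\Lambda$-orbits of $q$-simplices of
$Y$, and identify chains with cochains in $\mathcal H=\ell^2C_q(Y)$. Consider
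measurable families $W=(W_\omega)$ of closed subspaces of $\mathcal H$, indexed by
$\omega\in\G\backslash G$, such that $W_{\omega\lambda}=\lambda^{-1}W_\omega$ for
$\lambda\in\Lambda$. Put
$$\dim W=\sum_{i=1}^\nu\int\langle{\rm pr}_{W_\omega}\tau_i,\tau_i\rangle\,
d\mathbb P(\omega).$$
As $\Lambda$ preserves $\mathbb P$, this is the von Neumann dimension over
$L^\infty(\G\backslash G)\rtimes\Lambda$. In particular
$\dim(W\cap W')\ge\dim W+\dim W'-\nu$.

Let $W_1$ and $W_2$ be the constant families of cycles and of cocycles. Since
$W_2$ is the orthogonal complement of the boundaries,
$\dim W_1+\dim W_2=\nu+\beta$. Let $W$ be the family of chains vanishing on the
bad simplices. Its dimension is $\nu-e$, where
$e=\sum_i\mathbb P(\tau_i\text{ is bad})$. By Proposition \ref{orth} the families
$W_1\cap W$ and $W_2\cap W$ are orthogonal. Hence $\nu+\beta-2e\le\nu$, that is,
$$\beta\le2e.$$

It remains to estimate $e$. Let $\Delta$ be the largest diameter of the $\tau_i$.
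For a fixed point $x\in\tau_i$, the image of $gx$ is uniformly distributed in
$M$. So the image of $g\tau_i$ meets $N_R(A)$ with probability at most
$$\frac{\Vol(N_{R+\Delta}(A))}{\Vol(M)}\le
\exp\bigl((n-1)(R+\Delta)\bigr)\frac{\Vol(A)}{\Vol(M)}.$$
By compactness, the probability that it meets $N_\eta(Z)$ tends, as $\eta\to0$,
to the probability that it meets $Z$. Lemma \ref{kin} now gives
$$\beta\Vol(M)\le2\kappa\Bigl(\sum_i\vol_q(\tau_i)\Bigr)\vol_k(Z)
+2\nu\exp\bigl((n-1)(R+\Delta)\bigr)\Vol(A).$$
All the constants depend only on $n$ and on the data fixed in Section 2.
\end{proof}

\section{Proof of Theorem A.}

We first turn a complex with elementary stabilizers into a carrier. The next
lemma plays the role of the blow-up procedure of \cite{DP}.

\begin{lem}\label{blow}
For $k\ge2$ there is a constant $c_k$ such that, for every choice of the cusp
neighborhoods $A$, there is a $k$-polyhedron $Z$ with
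$\vol_k(Z)\le c_k\,T_k(\G,E)$ for which $Z\cup A$ is a $k$-carrier.
\end{lem}

\begin{proof}
Let $P$ realize $T_k(\G,E)$, and let $P_\infty$ be the set of its points with
nontrivial stabilizer. After three barycentric subdivisions $P$ is a simplicial
complex, each simplex is fixed pointwise by its stabilizer, and $P_\infty$ is a
full subcomplex. Subdivide once more. Let $P_1$ be the union of the closed
simplices meeting $P_\infty$, and $P_2$ the union of those missing it. Each
component of $P_1$ contains exactly one component of $P_\infty$, and $\G$ acts
freely on $P_2$. The number of orbits of $k$-simplices has been multiplied by a
constant depending only on $k$.

Every nontrivial elementary subgroup of $\G$ lies in a unique maximal one, and
the stabilizer of a simplex is contained in the stabilizers of its faces. So the
nontrivial stabilizers of points of a component $Q$ of $P_1$ all lie in a single
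maximal elementary subgroup. Let $C_Q\subset\Hy^n$ be its axis if it is
loxodromic, and the horoball over $A$ which it preserves if it is parabolic. The
set $C_Q$ is convex, and $C_{\gamma Q}=\gamma C_Q$.

Map the vertices of $P_2$ equivariantly to $\Hy^n$, sending those which lie in a
component $Q$ into $C_Q$. Extend by straight simplices to an equivariant map
$f:P_2\to\Hy^n$. By convexity $f(P_2\cap Q)\subset C_Q$. The diagonal action of
$\G$ on $P\times\Hy^n$ is free and the $C_Q$ are contractible. Hence the map
$(x,y)\mapsto f(x)$ on $P_2\times\Hy^n$ extends to an equivariant map
$F:P\times\Hy^n\to\Hy^n$ with $F(Q\times\Hy^n)\subset C_Q$ for all $Q$.

The map $F$ is equivariantly homotopic, along geodesics, to the second
projection. So the induced map $\bar F:(P\times\Hy^n)/\G\to M$ is homotopic to a
fiber bundle with $(k-1)$-connected fiber $P$. It is therefore onto on $H_k$ with
any local coefficients. Its image lies in $Z\cup A$, where $Z$ consists of the
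projections of the straight simplices of $f(P_2)$ and of finitely many closed
geodesics. Since $k\ge2$, these geodesics have zero $k$-volume, and a straight
$k$-simplex has volume at most $\pi/(k-1)!$ \cite{Th}.
\end{proof}

\begin{proof}[Proof of Theorem A]
The hypotheses force $k\ge2$. By Lemma \ref{blow} and Theorem B,
$\Vol(M)\le C\,(c_kT_k(\G,E)+\Vol(A))$. Letting $\Vol(A)\to0$ and using
$T_k(\G,E)\le T_k(\G)$, we obtain both inequalities on the right.

For those on the left we use the simplicial thick-thin decomposition of Bader,
Gelander and Sauer \cite{BGS}. It states that the thick part $M_+$ of $M$, whose
complement consists of cusps and of tubes around closed geodesics, has the
following property: the pair $(M_+,\partial M_+)$ is homotopy equivalent to a
simplicial pair $(K,K')$ with at most $C(n)\Vol(M)$ simplices. Let
$(\widetilde K,\widetilde K')$ be the $\G$-cover corresponding to the preimage
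$\widetilde M_+\subset\Hy^n$.

Each component of the preimage of the thin part is contractible, has connected
boundary, and has elementary stabilizer. So attaching a cone to each component of
$\widetilde K'$ turns $\widetilde K$ into a contractible complex with elementary
vertex stabilizers. Its $k$-skeleton shows that $T_k(\G,E)\le C\Vol(M)$.

Finally, $\Hy^n$ is obtained from $\widetilde M_+$, up to homotopy, by attaching
one $(n-1)$-cell for each lifted tube. Hence $\widetilde K$ is
$(n-3)$-connected. For $k\le n-2$ its $k$-skeleton shows that
$T_k(\G)\le C\Vol(M)$.
\end{proof}

\section{Proof of Theorem C.}

A {\it wall} of a closed hyperbolic manifold is a closed, connected, embedded,
two-sided, totally geodesic hypersurface. A {\it wall class} of the manifold, or
of its fundamental group, is a real linear combination of classes in $H^1$ dual
to walls. Wall classes restrict to wall classes on finite covers. They also
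restrict to wall classes on a wall, since distinct walls meet transversally.

\begin{lem}\label{tower}
Let $M$ be as in Theorem C. There is a subgroup $\G$ of finite index in
$\pi_1(M)$ with normal subgroups of finite index $\G=\G_0\ge\G_1\ge\cdots$ such
that $\bigcap\G_i=1$ and $\G_{i+1}$ contains the common kernel $N_i$ of the wall
classes of $\G_i$.
\end{lem}

\begin{proof}
By Bergeron, Haglund and Wise \cite{BHW} (see also \cite{HW}), there are a
subgroup $\G$ of finite index and a $\G$-invariant family of hyperplanes in
$\Hy^n$, projecting to finitely many walls, such that $\G$ acts freely on the
dual cube complex with special quotient. This gives an injective homomorphism
$\rho$ from $\G$ to a finitely generated right-angled Coxeter group $J$, and a
$\rho$-equivariant cubical map to the Davis complex of $J$. In particular each
hyperplane of the family is assigned a mirror of $J$.

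Let $\G_{i+1}$ consist of the elements of $\G_i$ which cross every $\G_i$-orbit
of hyperplanes of the family an even number of times. By induction it is normal
of finite index in $\G$, and it contains $N_i$.

By doubling the fundamental chamber repeatedly, Agol
\cite[proof of Theorem 2.2]{Ag} constructs a chain $J=J_0>J_1>\cdots$ with trivial
intersection, in which $J_{i+1}$ consists of the elements of $J_i$ crossing a
certain $J_i$-orbit of mirrors an even number of times. If
$\rho(\G_i)\subset J_i$, the hyperplanes assigned to these mirrors form a union
of $\G_i$-orbits, and so $\rho(\G_{i+1})\subset J_{i+1}$. Hence $\bigcap\G_i=1$.
\end{proof}

We keep this group $\G$ until the end of the section. The $N_i$ are normal in
$\G$, they decrease, and $\G_i/N_i$ is free abelian of finite rank. Thus $\G$ is
RFRS in the sense of \cite{Ag}, and $\Q\G$ embeds in its Linnell skew field. For
$H\le\G$ let $D(H)$ be the skew subfield generated by $\Q H$. We use two standard
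facts, see \cite{Ki,Fi,OS}.

\begin{itemize}
\item[(D1)] If $L$ is normal in $H$, then $D(L)$ and $H$ generate a crossed
product $D(L)*(H/L)$. If $H/L$ is finite, this ring is $D(H)$. If $H/L$ is free
abelian of finite rank, its Ore field of fractions is $D(H)$.
\item[(D2)] The dimension of $H_j(H;D(H))$ over $D(H)$ is $b_j^{(2)}(H)$.
\end{itemize}

Write $\mathcal D_j(H)=H_j(H;D(H))$. By (D1) its vanishing is inherited by normal
subgroups of finite index. Suppose that $H/L$ is free abelian of finite rank. By
Shapiro's lemma $\mathcal D_j(L)$ is a module over $D(L)*(H/L)$, and
$\mathcal D_j(H)$ is its Ore localization. Therefore
\begin{equation}\label{tors}
\mathcal D_j(H)=0\iff\mathcal D_j(L)\text{ is a torsion module over }D(L)*(H/L).
\end{equation}

The following proposition says that each wall class costs only half a degree of
vanishing. For one class in odd dimensions, compare Chen \cite{Ch}, who also
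argues with totally geodesic hypersurfaces. The growth count in Case 2 is of the
kind used in \cite{BG}.

\begin{prop}\label{vanish}
Let $H\le\G$ be the fundamental group of a closed hyperbolic $d$-manifold (a
circle if $d=1$). Let $N$ be the common kernel of integral wall classes
$\varphi_1,\dots,\varphi_s$ of $H$. Then $\mathcal D_j(N)=0$ whenever $2j+s<d$.
\end{prop}

\begin{proof}
We argue by induction on $s$, for all $d$ at once. The case $s=0$ follows from
(D2) and Dodziuk's theorem. Let $s\ge1$. We may assume that the $\varphi_i$ are
linearly independent.

\medskip

\noindent{\bf Case 1. The class $\varphi_1$ is dual to a wall $W$.}
Represent $\varphi_1$ by a map to $\R/\Z$ having $W$ as the regular preimage of
$0$. Lift it to a function $f$ on $X=\Hy^d/N$, and put $X^\pm=\{\pm f\ge0\}$. Each
component of $f^{-1}(0)$ is the cover of $W$ defined by the restrictions of
$\varphi_2,\dots,\varphi_s$. Since $2j+(s-1)<d-1$, induction gives
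$H_j(f^{-1}(0);D(N))=0$. By the Mayer--Vietoris sequence, the images $I^\pm$ of
$H_j(X^\pm;D(N))$ in $\mathcal D_j(N)$ satisfy $I^+\cap I^-=0$.

Let $N'$ be the common kernel of $\varphi_2,\dots,\varphi_s$, and let $t\in N'$
generate $N'/N\cong\Z$, with $\varphi_1(t)>0$. By induction
$\mathcal D_j(N')=0$. So by (\ref{tors}) every $z\in\mathcal D_j(N)$ satisfies a
nontrivial relation $\sum c_at^az=0$ with $c_a\in D(N)$. Solving this relation and
its translates for their lowest terms, we see that the $D(N)$-span of
$\{t^az:a\ge a_0\}$ does not depend on $a_0$. For large $a_0$ it lies in $I^+$,
since $z$ is represented by a cycle with compact support. Hence $z\in I^+$.
Symmetrically $z\in I^-$, and so $z=0$.

\medskip

\noindent{\bf Case 2. General wall classes.}
Choose walls whose dual classes $\psi_1,\dots,\psi_r$ are linearly independent and
span a space containing the $\varphi_i$. Let $L$ be the common kernel of the
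$\psi_i$. Choose $t_1,\dots,t_r\in H$ with $\psi_i(t_{i'})\ne0$ exactly when
$i=i'$, and write $t^a=t_1^{a_1}\cdots t_r^{a_r}$. Fix $z\in\mathcal D_j(L)$.

Call $a\in\Z_{\ge0}^r$ {\it redundant} if $t^az$ is a $D(L)$-linear combination of
elements $t^bz$ with $b\in\Z_{\ge0}^r$ smaller than $a$ in the
degree-lexicographic order. The set of redundant vectors is stable under adding
$\Z_{\ge0}^r$. Let $I\subset\{1,\dots,r\}$ have $r-s$ elements. The group
generated by $L$ and the $t_i$, $i\in I$, has finite index in
$\bigcap_{i\notin I}\ker\psi_i$. By Case 1 and (\ref{tors}), there is therefore a
redundant vector supported in $I$. If $r=s$ this says that $z=0$. Otherwise it
shows that a non-redundant vector has at most $r-s-1$ coordinates larger than some
constant.

Consequently the elements $t^az$ with $0\le a_i\le2\rho$ span a $D(L)$-space of
dimension $O(\rho^{r-s-1})$. Multiplying by a monomial, the same holds for the box
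$|a_i|\le\rho$. But $N/L$ has rank $r-s$, so at least
${\rm const}\cdot\rho^{r-s}$ of the monomials in this box belong to $N$. For large
$\rho$ we obtain a linear relation, which shows that $z$ is torsion over
$D(L)*(N/L)$. Now apply (\ref{tors}).
\end{proof}

We next need the fibering theorem of Kielak \cite{Ki} and Fisher \cite{Fi}, with
the additional information that the character can be taken to be a wall class.
The proof is essentially that of Okun and Schreve \cite{OS}, applied to the chain
of Lemma \ref{tower}. We include it because we depend on this refinement.

\begin{prop}\label{fiber}
Let $K\le\G$ be of type $\FP_m(\Q)$, $m\ge1$, with $\mathcal D_j(K)=0$ for
$j\le m$. Then for every large $l$ there is an integral wall class of $\G_l$ whose
restriction to $K\cap\G_l$ is nonzero and has kernel of type $\FP_m(\Q)$.
\end{prop}

\begin{proof}
Put $H_i=K\cap\G_i$, $K_0=K$, $K_{i+1}=K\cap N_i$ and $D_i=D(K_i)$. These
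subgroups are normal in $K$, $K_{i+1}\le K_i\le H_i$, and $\bigcap K_i=1$. Choose
a real wall class $a_i$ of $\G_i$ with kernel $N_i$.

For a coset $c=H_ig$ in $K$, the formula $a_i^c(u)=a_i(gug^{-1})$ defines an
injective character of $K_i/K_{i+1}$. By (D1) every $x\in D_i$ has a
{\it $c$-expansion} $\sum x_uu$. Here $x_u\in D_{i+1}$, the $u$ represent distinct
elements of $K_i/K_{i+1}$, and only finitely many terms have $a_i^c(u)$ below any
given bound. Let $\lambda_c(x)$ be the least value of $a_i^c(u)$ that occurs. We
call the corresponding term the leading term.

For $l\ge0$ and $\ve>0$ consider the wall class $\psi=\sum_{i\le l}\ve^ia_i$ of
$\G_l$, restricted to $H_l$. By (D1), $D(H_l)$ embeds in the skew field of such
series with respect to $\psi$, with coefficients in $D(\ker\psi)$. This skew field
has a valuation $v$ extending $\psi$. It contains the Novikov ring
$\widehat{\Q H_l}^{\psi}$, which consists of the series with coefficients in
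$\Q[\ker\psi]$. Choose representatives $g_\mu$ of the cosets of $H_l$ in $K$. The
formula $g_\mu x=\sum_\nu x_{\mu\nu}g_\nu$ represents $D(K)$ by matrices over
$D(H_l)$.

Call $x\in D(K)$ {\it good} if all $x_{\mu\nu}$ lie in $\widehat{\Q H_l}^{\psi}$
whenever $l$ is large enough and $\ve$ is small enough in terms of $l$. The good
elements form a ring containing $\Q K$. We shall prove that every element is good.

\medskip

\noindent{\bf Step 1.} {\it An estimate.}
Fix $l$. Choose functions $f_i:K\to\R$ with $f_i(hg)=a_i(h)+f_i(g)$ for
$h\in H_i$, and put $f=\sum_{i\le l}\ve^if_i$. For $i\le l$ the matrix of
$x\in D_i$ is block diagonal, with one block for each coset $c$ of $H_i$. Put
$$w_c(x)=\min\{v(x_{\mu\nu})+f(g_\nu)-f(g_\mu):g_\mu,g_\nu\in c\}.$$
Then $w_c(xy)\ge w_c(x)+w_c(y)$ and $w_c(x+y)\ge\min(w_c(x),w_c(y))$. We claim
that for fixed nonzero $x\in D_i$, as $\ve\to0$,
\begin{equation}\label{est}
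w_c(x)\ge\ve^i\lambda_c(x)-O(\ve^{i+1}).
\end{equation}

We use descending induction on $i$. For $u\in K_i$ and $g=g_\mu\in c$, the element
$gug^{-1}$ lies in $H_i$ and is killed by $a_0,\dots,a_{i-1}$. So
$f(gu)-f(g)=\ve^ia_i^c(u)+O(\ve^{i+1})$, which gives (\ref{est}) for $x=u$. For
$y\in D_{i+1}$ we have $w_c(y)\ge-O(\ve^{i+1})$. This is the inductive hypothesis
if $i<l$. If $i=l$ it holds because the matrix of $y$ is diagonal with entries in
$D(\ker\psi)$. Thus (\ref{est}) holds for all finite sums $\sum x_uu$.

A general $x$ can be written as $(1-z)^{-1}y$, where $y$ and $z$ are finite sums
and $\lambda_c(z)>0$. Then $\lambda_c(x)=\lambda_c(y)$, and $w_c(z)>0$ for small
$\ve$. From $x=y+zx$ we get $w_c(x)\ge w_c(y)$. This proves (\ref{est}).

\medskip

\noindent{\bf Step 2.} {\it Every element is good.}
For $i\le p$ define $R_i^p\subset D_i$ by descending induction on $i$. Put
$R_p^p=\Q K_p$, and let $R_i^p$ consist of the good elements of $D_i$ all of whose
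expansions have coefficients in $R_{i+1}^p$. Conjugation by $K$ permutes the
expansions and preserves goodness. It follows inductively that $R_i^p$ is a ring,
invariant under conjugation by $K$, which contains $\Q K_i$ and (if $i<p$)
$R_{i+1}^p$. These rings increase with $p$. Let $R_i=\bigcup_pR_i^p$.

Suppose that $x\in R_i$ is nonzero and that the leading coefficients of its
finitely many expansions are invertible in $R_{i+1}$. We show that $x$ is
invertible in $R_i$. Take $p$ so large that $x\in R_i^p$ and these inverses lie in
$R_{i+1}^p$. For each $c$ factor out the leading term, $x=x_uu(1-z)$, so that
$z\in R_i^p$ and $\lambda_c(z)>0$. The geometric series shows that the
$c$-expansion of $x^{-1}$ has coefficients in $R_{i+1}^p$. By (\ref{est}),
$w_c(z)>0$ for small $\ve$. So the geometric series of the $c$-block of $z$
converges over $\widehat{\Q H_l}^{\psi}$, and the $c$-block of $x^{-1}$ has
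entries in this ring. As $c$ was arbitrary, $x^{-1}$ is good and lies in $R_i^p$.

Now let $x\in\Q K_i$ be nonzero. Its support injects into $K/K_p$ for some $p>i$.
This property passes to the coefficients of $x$, and in $\Q K_p$ it characterizes
the multiples of group elements. So the preceding paragraph, with descending
induction on $i$, shows that $x$ is invertible in $R_i$. Thus for every $p$ the
nonzero elements of $R_p^p$ are invertible in $R_p$. A second descending induction
shows that the nonzero elements of $R_i^p$ are invertible in $R_i$. Hence $R_0$ is
a skew field containing $\Q K$, and $R_0=D(K)$.

\medskip

\noindent{\bf Step 3.} {\it Conclusion.}
Take a free resolution of $\Q$ over $\Q K$, finitely generated in degrees at most
$m$. After tensoring with $D(K)$ it has a contraction in these degrees, which
involves finitely many elements of $D(K)$. Apply Step 2 to the sequences $(a_i)$
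and $(-a_i)$. For large $l$ and small $\ve$ we obtain
$$H_j\bigl(H_l;\widehat{\Q H_l}^{\pm\psi}\bigr)=0\qquad(j\le m).$$
For $j=0$ this forces $\psi\ne0$ on $H_l$. The condition is open in $\psi$, as one
sees by truncating the contractions. So it also holds for a rational, hence for an
integral, wall class of $\G_l$. For an integral character it implies that the
kernel is of type $\FP_m(\Q)$, by the theorems of Sikorav and Bieri--Renz in the
form given in \cite{Fi} (see Theorem 5.3 there, and \cite[Theorem 5.1]{BR}).
\end{proof}

It remains to turn successive fiberings into small carriers.

\begin{dfn}
Let $K$ be of type $\FP_m(\Q)$. Let $F$ be a free resolution of $\Q$ over $\Q K$,
with finite bases in degrees at most $m$, and call the $K$-translates of the basis
elements cells. We say that $K$ is {\bf $m$-sparse} if for every $\ve>0$ there are
a subgroup $K'$ of finite index and a set $\Sigma$ of $m$-cells, consisting of at
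most $\ve[K:K']$ orbits of $K'$, such that for every $\Q K'$-module $V$ each class
in $H_m(K';V)$ is represented by a cycle supported on $\Sigma$.
\end{dfn}

This does not depend on $F$, because a comparison map between two such resolutions
takes each $m$-cell to a combination of boundedly many cells. By Shapiro's lemma,
the same $\Sigma$ works for all subgroups of finite index in $K'$. So $K$ is
$m$-sparse if and only if a subgroup of finite index is. An infinite residually
finite group is 0-sparse, since with $F_0=\Q K$ one orbit of 0-cells suffices.

The next lemma uses long cyclic covers, as in the proof of L\"uck's mapping torus
theorem \cite{Lu}.

\begin{lem}\label{sparse}
Let $H=K\rtimes\langle t\rangle$, with $t$ of infinite order, and let $m\ge1$. If
$K$ is of type $\FP_m(\Q)$ and $(m-1)$-sparse, then $H$ is $m$-sparse.
\end{lem}

\begin{proof}
Let $F$ be a free resolution for $K$ with finite bases in degrees at most $m$, and
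let $b$ be the rank of $F_m$. Choose a chain map $\tau:F\to F$ over the identity of
$\Q$ with $\tau(gx)=(t^{-1}gt)\tau(x)$ for $g\in K$. It takes each $(m-1)$-cell to
a combination of at most $B$ cells, for some $B\ge1$. On
$\hat F=\Q H\otimes_{\Q K}F$ put $\theta(h\otimes x)=ht\otimes\tau(x)$. The mapping
cone of $1-\theta$ is a free resolution for $H$.

Fix $L\ge1$ and $\ve>0$, and let $K'$ and $\Sigma$ witness the $(m-1)$-sparseness
of $K$ for $\ve$. As $K$ is finitely generated, we may take $K'$ characteristic in
$K$. Then $H'=K'\rtimes\langle t^L\rangle$ has index $L[K:K']$ in $H$. For a
$\Q H'$-module $V$, the complex $V\otimes_{H'}\hat F$ is the direct sum of the
levels $V\otimes_{K'}(t^i\otimes F)$, $0\le i<L$, and $\theta$ raises the level by
one modulo $L$.

A class in $H_m(H';V)$ is represented by a pair $(x,y)$ of chains of degrees $m$
and $m-1$ in this complex, with
$$\partial y=0,\qquad\partial x+(1-\theta)y=0.$$
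We may add to it $((1-\theta)u,-\partial u)$ for any $m$-chain $u$. Denote by
$x_i,y_i$ the components of level $i$. Using $u$ of level 0, arrange that $y_0$ is
supported on $\Sigma$. Then, using $u$ of levels $1,\dots,L-1$ in turn, arrange
that $x_1=\dots=x_{L-1}=0$. This does not change $y_0$. The cycle condition now
gives $y_i=\theta^iy_0$ for $i<L$.

So $x$ is supported on the cells of level 0, and $y_i$ on the cells occurring in
$t^i\otimes\tau^i(\Sigma)$. These cells do not depend on $V$ or on the class, and
they account for at most $(b+LB^L\ve)[K:K']$ orbits of $H'$. The ratio of this
number to $[H:H']$ is $b/L+B^L\ve$. It can be made arbitrarily small by choosing
first $L$ and then $\ve$.
\end{proof}

\begin{proof}[Proof of Theorem C]
We construct groups $\G=K^0\ge K^1\ge\dots\ge K^k$ and integers
$0=l_0\le l_1\le\dots\le l_k$ such that $K^s$ is of type $\FP_{k-s+1}(\Q)$ and is
the common kernel of $s$ integral wall classes of $\G_{l_s}$. Suppose that $K^s$
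has been constructed. Since $2(k-s)+s<n$, Proposition \ref{vanish} gives
$$\mathcal D_j(K^s)=0\qquad(j\le k-s).$$
If $s<k$, apply Proposition \ref{fiber} with $m=k-s$. It gives $l_{s+1}\ge l_s$
and a further wall class, whose kernel $K^{s+1}$ in $K^s\cap\G_{l_{s+1}}$ is of
type $\FP_{k-s}(\Q)$ and satisfies
$K^s\cap\G_{l_{s+1}}\cong K^{s+1}\rtimes\Z$.

The group $K^k$ is infinite, because $\mathcal D_0(K^k)=0$, and it is residually
finite. So it is 0-sparse. By Lemma \ref{sparse} and descending induction, $K^s$
is $(k-s)$-sparse for every $s$. Thus $\G$ is $k$-sparse.

Take as resolution the simplicial chain complex of the triangulation of $\Hy^n$
lifted from $M$. We obtain a subgroup $\G'$ of finite index and at most
$\ve[\G:\G']$ simplices of dimension $k$ in $M'=\Hy^n/\G'$ which support a
representative of every class in $H_k(M';V)$, for every $V$. Their union is the
required $k$-carrier.
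\end{proof}

\section{Concluding remarks and questions.}

Our lower bound for $T_k$ uses only that a $(k-1)$-connected complex gives a
$k$-carrier. By Theorem C no argument of this kind can work for $k<n/2$. However,
the kernels $K^s$ are only known to have homological finiteness properties over
$\Q$, and our construction does not produce highly connected complexes.

\begin{ques}
Is the infimum of $T_k(\pi_1M)/\Vol(M)$ over closed hyperbolic $n$-manifolds equal
to zero for every $k<n/2$?
\end{ques}

The proof of Theorem B relies on totally geodesic subspaces of dimension
$2(n-k)$, which are not available in variable curvature.

\begin{ques}
Does Theorem B hold for closed manifolds of pinched negative curvature, with a
constant depending on the dimension and the pinching?
\end{ques}

\end{document}
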